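\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Defi}[Theo]{Definition}
\newtheorem{Ques}[Theo]{Question}
\newtheorem{Rema}[Theo]{Remark}

\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}

\begin{document}

\title[Bohnenblust--Hille and influence inequalities]{Degree-free Bohnenblust--Hille and influence inequalities on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Through its Fourier--Walsh expansion, a function on the Boolean cube is a multi-affine polynomial. We prove that on the torus $\T^N$ all such polynomials satisfy $\|f\|_2\leq\|f\|_1^{11/20}\|f\|_\infty^{9/20}$, which improves the exponent in H\"older's inequality uniformly in the degree and the dimension. We deduce that for complex $m$-linear forms the Bohnenblust--Hille inequality holds with constant one for the exponent $2m/(m+\frac1{10})$, and that the analogous inequality for multi-affine polynomials holds with an absolute constant. Moreover, every multi-affine polynomial bounded by one on $\T^N$ has a variable of influence at least $(\Var f/11)^{11}$, whatever its degree; it satisfies the entropy--influence inequality with $L_1$-influences; and if its degree is $d$, it is close to a function of polynomially many variables in $d$. On the Boolean cube the first and the third of these statements are false, while the second would imply the conjecture of Friedgut and Kalai.
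\end{abstract}

\maketitle

\section{Introduction}

Estimates for Bohr radii and Sidon constants depend on knowing how widely the Fourier spectrum of a bounded polynomial can be spread. Defant, Masty{\l}o and P\'erez \cite{DMPBohr} carried this circle of problems from the torus $\T^N$ to the Boolean cube $\{\pm1\}^N$, where it meets some well-known questions on influences and Fourier entropy. In both settings the available inequalities are free of the dimension, but their constants grow with the degree.

The purpose of this article is to remove the dependence on the degree for Fourier--Walsh polynomials, and in particular for multilinear forms, when their size is measured on the torus.

The inequality of Bohnenblust and Hille \cite{BH} states that for each $m\in\N$ there is a least constant $B_m$ such that for all $n$ and all $m$-linear forms $T\colon\C^n\times\dots\times\C^n\to\C$
\begin{equation}\label{BH}
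\Big(\sum_{i_1,\dots,i_m=1}^n|T(e_{i_1},\dots,e_{i_m})|^{\frac{2m}{m+1}}\Big)^{\frac{m+1}{2m}}\leq B_m\|T\|_\infty ,
\end{equation}
where $\|T\|_\infty$ is the supremum of $|T|$ on $\T^n\times\dots\times\T^n$. The exponent cannot be lowered. It is a long-standing question whether the sequence $(B_m)$ is bounded; see \cite{PTsharp} for a discussion. Bayart, Pellegrino and Seoane-Sep\'ulveda \cite{BPS} proved that
\begin{equation}\label{BPS}
B_m\leq C\,m^{\frac{1-\gamma}{2}},
\end{equation}
with Euler's constant $\gamma$. For homogeneous polynomials the corresponding constants were shown to be at most exponential in \cite{Annals}, subexponential in \cite{BPS}, and of polynomial growth in recent work of Pellegrino and Teixeira \cite{PTpoly}. On the Boolean cube, the subexponential bound of \cite{DMPFourier}, which is the main tool for homogeneous functions in \cite{DMPBohr}, has also been improved to a polynomial one \cite{Iva,STV}.

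Lowering the demands on the exponent does not make the growth in these results disappear. Interpolation between \eqref{BPS} and Parseval's identity gives, for the exponent
\begin{equation}\label{scale}
\frac{2m}{m+\vartheta},\qquad 0<\vartheta\leq1,
\end{equation}
a constant of order $m^{\vartheta(1-\gamma)/2}$, which is bounded only if $\vartheta=O(1/\log m)$. Constants independent of the degree are known under additional assumptions: when each monomial involves a bounded number of variables \cite{MNP}, and when $\|T\|_\infty$ is replaced by the larger completely bounded norm \cite{ADEP}. To our knowledge, no such bound was known for general forms and any fixed $\vartheta>0$.

Let us fix the notation. We write $[N]=\{1,\dots,N\}$ and $z^S=\prod_{j\in S}z_j$. A polynomial on $\C^N$ is multi-affine if it has the form
\[
f(z)=\sum_{S\subset[N]}\widehat f(S)\,z^S ,
\]
that is, if it is the Fourier--Walsh expansion of a complex function on $\{\pm1\}^N$. All norms $\|f\|_p$ are taken on $\T^N$ with respect to its Haar probability measure $dz$, and logarithms are natural.

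\begin{Defi}
The variance of a multi-affine polynomial $f$ and the influence of its $j$th variable are
\[
\Var f=\sum_{S\neq\emptyset}|\widehat f(S)|^2\quad\text{ and }\quad
\Inf_j f=\sum_{S\ni j}|\widehat f(S)|^2=\|\partial_jf\|_2^2 .
\]
\end{Defi}

These are the usual variance and influences of $f$ as a function on the cube. We consider three classes:

\begin{enumerate}
\setlength\itemsep{0.6em}
\item[] $\mathcal W^N$ := all multi-affine polynomials on $\C^N$,
\item[] $\mathcal L^n_m$ := all $m$-linear forms on $\C^n\times\dots\times\C^n$, a subclass of $\mathcal W^{mn}$,
\item[] $\mathcal W^N_{\leq d}$ := all $f\in\mathcal W^N$ of degree at most $d$.
\end{enumerate}

\medskip
\noindent
In section \ref{sec:all} we prove the inequality on which everything else rests (Theorem \ref{Theo:main}): for all $f\in\mathcal W^N$
\[
\|f\|_2\leq\|f\|_1^{\frac{11}{20}}\,\|f\|_\infty^{\frac9{20}} .
\]
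It implies (Theorem \ref{Theo:influence}) that whenever $\|f\|_\infty\leq1$
\[
\max_j\Inf_jf\geq\Big(\frac{\Var f}{11}\Big)^{11}.
\]
This is an estimate of the type conjectured by Aaronson and Ambainis \cite{AA} for the cube, and recently proved there \cite{Tur}, except that the degree does not appear in it. We also obtain a counterpart on $\T^N$ of the entropy--influence conjecture of Friedgut and Kalai \cite{FK} (Corollary \ref{Coro:entropy}).

In section \ref{sec:forms} we show that for $\vartheta=\frac1{10}$ the constant for the exponent \eqref{scale} is exactly one (Theorem \ref{Theo:forms}): for all $m,n$ and all $T\in\mathcal L_m^n$
\[
\Big(\sum_{i_1,\dots,i_m=1}^n|T(e_{i_1},\dots,e_{i_m})|^{\frac{20m}{10m+1}}\Big)^{\frac{10m+1}{20m}}\leq\|T\|_\infty .
\]
Section \ref{sec:degree} extends this to $\mathcal W^N_{\leq d}$ with the constant $\sqrt5$ (Theorem \ref{Theo:degree}). There we also show that a bounded polynomial of this class can be approximated in $L_2$ by one with $2^{O(d)}$ monomials, and by one in $d^{O(1)}$ variables.

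We do not reach $\vartheta=1$, so the boundedness of $(B_m)$ is not decided here. Nor do we prove these estimates for the supremum norm over the cube: several of them fail there, and Question \ref{Ques:cube} asks about the Bohnenblust--Hille estimate.

\section{Case 1: All multi-affine polynomials}\label{sec:all}

The following theorem says that the modulus of a multi-affine polynomial never resembles the indicator function of a small subset of the torus.

\begin{Theo}\label{Theo:main}
For each $N\in\N$ and every $f\in\mathcal W^N$
\begin{equation}\label{main}
\|f\|_2\leq\|f\|_1^{\frac{11}{20}}\,\|f\|_\infty^{\frac9{20}} .
\end{equation}
\end{Theo}

Let us compare this with the neighbouring situations. By H\"older's inequality every function satisfies $\|f\|_2\leq\|f\|_1^\theta\|f\|_\infty^{1-\theta}$ with $\theta=\frac12$. On the Boolean cube no $\theta>\frac12$ is admissible, even with an additional constant, because $\prod_j\frac{1+x_j}2$ is the indicator function of a point. The same is true for arbitrary polynomials on $\T$: for $f(z)=\big(\frac1n\sum_{k=0}^{n-1}z^k\big)^2$ we have $\|f\|_\infty=1$, $\|f\|_1=\frac1n$ and $\|f\|_2^2\geq\frac1{2n}$. For the classes $\mathcal W^N$, the polynomial $1+z_1$ shows that every admissible $\theta$ satisfies
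\begin{equation}\label{thetamax}
\theta\leq\frac{\log2}{2\log(\pi/2)}=0.767\ldots
\end{equation}

The idea of the proof is to choose a point with density $|f|^2$, one coordinate after another, and to push each coordinate further in the direction in which its conditional law is biased. Such triangular changes of variables are modelled on the Knothe map and on F\"ollmer's drift (see \cite{Lehec}). The difficulty is that moving one coordinate may completely change the way in which $f$ depends on the later ones. We therefore let the size of the push be a complex number $\zeta$. Real values of $\zeta$ act by M\"obius transformations of the circle. Imaginary values act by unitary matrices, and here it is essential that $f$ is multi-affine. The three lines lemma then combines the two kinds of information.

\subsection*{One variable}
Fix $b\in[0,1]$ and $\omega\in\T$. For $\zeta\in\C$ and $z\in\T$ define
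\begin{equation}\label{uv}
\begin{aligned}
u(\zeta,z)&=\cosh(\zeta b)+\overline\omega z\sinh(\zeta b),\\
v(\zeta,z)&=z\cosh(\zeta b)+\omega\sinh(\zeta b).
\end{aligned}
\end{equation}
In other words,
\[
\binom{u(\zeta,z)}{v(\zeta,z)}=e^{\zeta bA}\binom1z,
\qquad\text{where}\quad A=\begin{pmatrix}0&\overline\omega\\ \omega&0\end{pmatrix}
\]
is a Hermitian matrix. For real $s$ we have $u(s,z)\neq0$ and $v(s,z)=z\,\overline{u(s,z)}$, and we put
\begin{equation}\label{phiJ}
\varphi(s,z)=\frac{v(s,z)}{u(s,z)}\in\T,\qquad J(s,z)=|u(s,z)|^2 .
\end{equation}
Finally, with $s_\pm=\max\{\pm s,0\}$, let
\[
P(s)=s+s^2+\tfrac13s_-^3,\qquad s\in\R .
\]

\begin{Lemm}\label{Lemm:one}
Let $\zeta\in\C$ and $s=\re\zeta$. Then for every bounded Borel function $F$ on $\T$ and every linear form $\ell$ on $\C^2$
\begin{gather}
\int_\T F(\varphi(s,z))\,\frac{dz}{J(s,z)}=\int_\T F(z)\,dz,\label{one1}\\
\int_\T\big|\ell\big(u(\zeta,z),v(\zeta,z)\big)\big|^2\frac{dz}{J(s,z)^2}=\int_\T|\ell(1,z)|^2dz .\label{one2}
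\end{gather}
Moreover, the probability density $g(z)=1+b\re(\overline\omega z)$ satisfies
\begin{gather}
\int_\T g(z)\log J(s,z)\,dz\leq b^2P(s),\label{one3}\\
\int_\T g(z)\log g(z)\,dz\leq(1-\log2)\,b^2 .\label{one4}
\end{gather}
\end{Lemm}

\begin{proof}
The map $z\mapsto\varphi(s,z)$ is a M\"obius transformation of $\T$ onto itself with complex derivative $u(s,z)^{-2}$. Hence \eqref{one1} is the change of variables formula.

Write $\zeta=s+it$ and $\ell'=\ell\circ e^{itbA}$. Then
\[
\big|\ell\big(u(\zeta,z),v(\zeta,z)\big)\big|^2=\big|\ell'\big(u(s,z),v(s,z)\big)\big|^2
=J(s,z)\,\big|\ell'\big(1,\varphi(s,z)\big)\big|^2 .
\]
By \eqref{one1}, the left-hand side of \eqref{one2} equals $\int_\T|\ell'(1,z)|^2dz$, which is the square of the Euclidean norm of $\ell'$. Since $e^{itbA}$ is unitary, $\ell$ and $\ell'$ have the same Euclidean norm, and \eqref{one2} follows.

For the last two claims we may assume that $\omega=1$. For $-1\leq\tau\leq1$ the expansion $\log|1+\tau z|^2=2\re\sum_{k\geq1}(-1)^{k-1}\tau^kz^k/k$ holds in $L_2(\T)$, and it gives
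\begin{equation}\label{logint}
\int_\T g(z)\log|1+\tau z|^2\,dz=b\tau .
\end{equation}
Taking $\tau=\tanh(sb)$, we see that the integral in \eqref{one3} equals
\[
2\log\cosh(sb)+b\tanh(sb).
\]
Now \eqref{one3} follows from $b\leq1$ and the inequalities $2\log\cosh x\leq x^2$ and $\tanh x\leq x+\frac13x_-^3$, which hold for all real $x$.

Next, the series $(1+x)\log(1+x)=x+\sum_{k\geq2}\frac{(-x)^k}{k(k-1)}$ converges uniformly on $[-1,1]$, and the odd moments of $\re z$ vanish. So the integral in \eqref{one4} is a power series in $b^2$ with nonnegative coefficients and without constant term. It is therefore at most $b^2$ times its value at $b=1$. For $b=1$ we have $g(z)=\frac12|1+z|^2$, and by \eqref{logint} this value is $1-\log2$.
\end{proof}

\subsection*{Several variables}
Fix $f\in\mathcal W^N$ with $\|f\|_2=1$, and let $\mu$ be the probability measure $|f|^2dz$ on $\T^N$. For $0\leq k\leq N$ consider the marginal density
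\[
\rho_k(z_1,\dots,z_k)=\int_{\T^{N-k}}|f(z)|^2\,dz_{k+1}\cdots dz_N .
\]
For $k\geq1$ it is, as a function of $z_k$, a nonnegative trigonometric polynomial of degree at most one with mean $\rho_{k-1}$. Hence
\begin{equation}\label{conditional}
\rho_k=\rho_{k-1}\,g_k,\qquad g_k=1+b_k\re(\overline{\omega}_kz_k),
\end{equation}
where $b_k\in[0,1]$ and $\omega_k\in\T$ are Borel functions of $z_1,\dots,z_{k-1}$. (We put $b_k=0$ where $\rho_{k-1}=0$, and $\omega_k=1$ where $b_k=0$.) Thus $|f|^2=g_1\cdots g_N$, and $g_k$ is the conditional density of $z_k$ given $z_1,\dots,z_{k-1}$ under $\mu$. Define
\[
E=\int\log|f|^2\,d\mu\quad\text{ and }\quad Q=\int\sum_{k=1}^Nb_k^2\,d\mu .
\]
Applying \eqref{one4} conditionally to each $g_k$ we obtain
\begin{equation}\label{EQ}
E\leq(1-\log2)\,Q .
\end{equation}

Let $u_k$, $v_k$, $\varphi_k$ and $J_k$ be given by \eqref{uv} and \eqref{phiJ} with $(b_k,\omega_k,z_k)$ in place of $(b,\omega,z)$. Apart from $\zeta$ or $s$, they depend only on $z_1,\dots,z_k$. For $\zeta\in\C$, $s\in\R$ and $z\in\T^N$ put
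\[
H(\zeta,z)=\sum_{S\subset[N]}\widehat f(S)\prod_{k\in S}v_k(\zeta,z)\prod_{k\notin S}u_k(\zeta,z),
\qquad
D(s,z)=\prod_{k=1}^NJ_k(s,z).
\]
The function $H(\cdot,z)$ is entire and $H(0,z)=f(z)$. Since $|u_k|,|v_k|\leq e^{|\zeta|}$,
\begin{equation}\label{growth}
|H(\zeta,z)|\leq2^Ne^{N|\zeta|}.
\end{equation}
We may therefore define
\[
U(\zeta)=\int\log|H(\zeta,z)|^2\,d\mu(z)\in[-\infty,\infty),
\]
and $U(0)=E$.

\begin{Lemm}\label{Lemm:several}
For every $\zeta\in\C$
\begin{equation}\label{Ucomplex}
U(\zeta)\leq E+2\,Q\,P(\re\zeta).
\end{equation}
If $1\leq p\leq\infty$ and $r=2/p$, then for every $s\in\R$
\begin{equation}\label{Ureal}
U(s)\leq\log\|f\|_p^2+rE+(1+r)\,Q\,P(s).
\end{equation}
\end{Lemm}

\begin{proof}
Applying \eqref{one3} conditionally to each $J_k$ gives
\begin{equation}\label{logD}
\int\log D(s,z)\,d\mu(z)\leq Q\,P(s),\qquad s\in\R .
\end{equation}
Also, Jensen's inequality for the function $F/|f|^2$ shows that every bounded Borel function $F\geq0$ on $\T^N$ satisfies
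\begin{equation}\label{Jensen}
\int\log F\,d\mu\leq E+\log\int_{\T^N}F\,dz .
\end{equation}

Let $s=\re\zeta$. We claim that
\begin{equation}\label{isometry}
\int_{\T^N}\frac{|H(\zeta,z)|^2}{D(s,z)^2}\,dz=\|f\|_2^2=1 .
\end{equation}
Note that $H$ is linear in each of the $N$ pairs $(u_k,v_k)$. If $z_1,\dots,z_{N-1}$ are fixed, then so are $b_N$, $\omega_N$ and all $u_k,v_k,J_k$ with $k<N$. By \eqref{one2} the integral does not change if we replace $(u_N,v_N)$ by $(1,z_N)$ and delete the factor $J_N$. After this replacement the integrand depends on $z_{N-1}$ only through $u_{N-1}$, $v_{N-1}$ and $J_{N-1}$. So we can fix all the other variables and apply \eqref{one2} to $z_{N-1}$. After $N$ such steps the integrand is $|f(z)|^2$, which proves the claim. Now \eqref{Ucomplex} follows from \eqref{Jensen} for $F=|H|^2/D^2$, together with \eqref{isometry} and \eqref{logD}.

For real $s$ let $\Phi_s(z)=(\varphi_1(s,z),\dots,\varphi_N(s,z))\in\T^N$. Then
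\begin{equation}\label{realH}
|H(s,z)|^2=D(s,z)\,|f(\Phi_s(z))|^2 .
\end{equation}
In view of \eqref{logD} this gives \eqref{Ureal} for $p=\infty$. For $p<\infty$ the same backward integration, with \eqref{one1} in place of \eqref{one2}, yields
\[
\int_{\T^N}\frac{|f(\Phi_s(z))|^p}{D(s,z)}\,dz=\|f\|_p^p .
\]
We apply \eqref{Jensen} to this integrand and multiply by $r$ to get
\[
\int\log|f\circ\Phi_s|^2\,d\mu\leq\log\|f\|_p^2+rE+r\int\log D(s,z)\,d\mu(z).
\]
Combined with \eqref{realH} and \eqref{logD}, this is \eqref{Ureal}.
\end{proof}

We need Hirschman's form of the three lines lemma \cite{Hir} (see also \cite[Chapter V, Lemma 4.2]{SW}), at the midpoint of the strip. Let $\nu$ be the probability measure $dy/\cosh(\pi y)$ on $\R$.

\begin{Theo}[Hirschman]
Let $F$ be continuous on the strip $0\leq\re w\leq1$ and holomorphic in its interior, and assume that $\log|F(w)|\leq Ce^{a|\im w|}$ for some $C>0$ and $a<\pi$. Then
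\begin{equation}\label{Hirschman}
2\log|F(\tfrac12)|\leq\int_\R\log|F(iy)|\,d\nu(y)+\int_\R\log|F(1+iy)|\,d\nu(y).
\end{equation}
\end{Theo}

\begin{proof}[Proof of Theorem \ref{Theo:main}]
We may assume that $\|f\|_2=1$, and we keep the preceding notation. For $\kappa\in\R$ let $\zeta(w)=\kappa(\frac14-w^2)$. Then $\zeta(\frac12)=0$, and for real $y$
\[
\zeta(iy)=\kappa\,\alpha(y),\qquad\re\zeta(1+iy)=\kappa\,\beta(y),
\]
where $\alpha(y)=y^2+\frac14$ and $\beta(y)=y^2-\frac34$. In particular, $\zeta(iy)$ is real.

By \eqref{growth} we can apply \eqref{Hirschman} to $F(w)=H(\zeta(w),z)$ for each $z$. We integrate with respect to $\mu$ and change the order of integration, which is legitimate because \eqref{growth} bounds the integrands from above by a multiple of $1+y^2$. This gives
\[
2E\leq\int_\R U(\zeta(iy))\,d\nu(y)+\int_\R U(\zeta(1+iy))\,d\nu(y).
\]
Using \eqref{Ureal} in the first integral and \eqref{Ucomplex} in the second, we get
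\begin{equation}\label{master}
(1-r)E-\log\|f\|_p^2\leq Q\Big((1+r)\int P(\kappa\alpha)\,d\nu+2\int P(\kappa\beta)\,d\nu\Big).
\end{equation}

Since $\int e^{ty}d\nu(y)=1/\cos(t/2)$ for $|t|<\pi$, the moments of $\nu$ of orders $2$, $4$ and $6$ are $\frac14$, $\frac5{16}$ and $\frac{61}{64}$. Consequently
\begin{align*}
\int\alpha\,d\nu&=\frac12,&\int\alpha^2d\nu&=\frac12,&\int\alpha^3d\nu&=\frac54,\\
\int\beta\,d\nu&=-\frac12,&\int\beta^2d\nu&=\frac12,&\int\beta^3d\nu&=\frac14 .
\end{align*}
As $\beta_-\leq\frac34$, we also have $\int\beta_-^3\,d\nu\leq\frac34\int\beta^2d\nu=\frac38$, and hence $\int\beta_+^3\,d\nu\leq\frac58$. The bracket in \eqref{master} equals
\[
\frac{r-1}2\,\kappa+\frac{r+3}2\,\kappa^2+\frac{1+r}3\int(\kappa\alpha)_-^3\,d\nu+\frac23\int(\kappa\beta)_-^3\,d\nu .
\]
For $p=\infty$ (so $r=0$) and $\kappa=\frac16$ it is at most
\[
-\frac1{12}+\frac1{24}+\frac1{216}\cdot\frac23\cdot\frac38=-\frac{35}{864},
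\]
and for $p=1$ (so $r=2$) and $\kappa=-\frac1{10}$ it is at most
\[
-\frac1{20}+\frac1{40}+\frac1{1000}\Big(\frac54+\frac23\cdot\frac58\Big)=-\frac7{300}.
\]
We have thus shown that
\[
\log\|f\|_\infty^2\geq E+\frac{35}{864}\,Q
\quad\text{ and }\quad
\log\|f\|_1^2\geq-E+\frac7{300}\,Q .
\]
By \eqref{EQ} it follows that
\[
9\log\|f\|_\infty^2+11\log\|f\|_1^2\geq\Big(\frac{35}{96}+\frac{77}{300}-2(1-\log2)\Big)Q\geq0,
\]
because $\frac{35}{96}+\frac{77}{300}=0.62125$ and $2(1-\log2)<0.62$. This is \eqref{main}.
\end{proof}

\subsection*{Influences}
The first application shows that a bounded multi-affine polynomial of any degree has an influential variable, and that most of its variance is carried by monomials which meet one small set of variables.

\begin{Theo}\label{Theo:influence}
Let $f\in\mathcal W^N$ with $\|f\|_\infty\leq1$. Then
\begin{equation}\label{AA}
\max_{j\in[N]}\Inf_jf\geq\Big(\frac{\Var f}{11}\Big)^{11}.
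\end{equation}
Moreover, for each $k\in\N$ there is a set $K\subset[N]$ with $|K|\leq k$ such that
\begin{equation}\label{hitting}
\sum_{S\neq\emptyset,\ S\cap K=\emptyset}|\widehat f(S)|^2\leq\frac{11}{k^{1/10}} .
\end{equation}
\end{Theo}

For $f\colon\{\pm1\}^N\to[-1,1]$ of degree $d$ it is shown in \cite{Tur} that some influence is at least $c\,(\Var f)^{5/2}/d^6$. There the degree cannot be omitted, since the majority function has variance one and influences of order $N^{-1/2}$. The results closest to \eqref{AA} are those of Bansal, Sinha and de Wolf \cite{BSW} and Escudero Guti\'errez \cite{EG} on block-multilinear forms. They have a better power of the variance, but they assume that the form is completely bounded. The polynomial $\frac1N\sum_jz_j$ shows that the power in \eqref{AA} cannot be smaller than $2$.

We use Theorem \ref{Theo:main} in the form
\begin{equation}\label{use}
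\big(\|h\|_2^2\big)^{\frac{10}{11}}\leq\|h\|_1\quad\text{ for all $h\in\mathcal W^N$ with $\|h\|_\infty\leq1$},
\end{equation}
together with a standard Cauchy estimate.

\begin{Lemm}\label{Lemm:Cauchy}
Let $f\in\mathcal W^N$ and $K\subset[N]$, and let $z$ be a point of the closed unit polydisc with $z_j=0$ for all $j\in K$. Then
\[
\sum_{j\in K}|\partial_jf(z)|\leq\|f\|_\infty .
\]
In particular, $\|\partial_jf\|_\infty\leq\|f\|_\infty$ for each $j$.
\end{Lemm}

\begin{proof}
Choose $\xi_j\in\T$ with $\xi_j\partial_jf(z)=|\partial_jf(z)|$. The polynomial $\lambda\mapsto f(z+\lambda\sum_{j\in K}\xi_je_j)$ is bounded by $\|f\|_\infty$ on the unit disc, and its derivative at zero is the sum in question. For the last claim take $K=\{j\}$ and note that $\partial_jf$ does not depend on $z_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theo:influence}]
Denote the sum in \eqref{hitting} by $V(K)$, and define
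\[
\Psi(t)=\min_{K\subset[N]}\big(V(K)+t|K|\big),\qquad t\geq0 .
\]
Let $t>0$ and let $K$ attain this minimum. For $j\in K$ let $h_j$ be the polynomial obtained from $\partial_jf$ by putting $z_i=0$ for all $i\in K$. Comparing $K$ with $K\setminus\{j\}$ we find that
\[
\|h_j\|_2^2=\sum_{S\cap K=\{j\}}|\widehat f(S)|^2=V(K\setminus\{j\})-V(K)\geq t .
\]
By Lemma \ref{Lemm:Cauchy} we have $\sum_{j\in K}|h_j|\leq1$ on $\T^N$. Hence \eqref{use} gives
\begin{equation}\label{sizeK}
|K|\,t^{\frac{10}{11}}\leq\sum_{j\in K}\|h_j\|_1\leq1 .
\end{equation}
The function $\Psi$ is continuous and piecewise linear, and $\Psi(0)=V([N])=0$. At each point of differentiability its slope is the cardinality of a minimizing set. Integrating the bound \eqref{sizeK} we obtain
\[
\Psi(t)\leq11\,t^{\frac1{11}},\qquad t\geq0 .
\]
If $t=\max_j\Inf_jf$, then $\Var f\leq V(K)+t|K|$ for every $K$. So $\Var f\leq\Psi(t)$, and \eqref{AA} follows. If $t=k^{-11/10}$, then a minimizing set satisfies $|K|\leq k$ and $V(K)\leq\Psi(t)\leq11k^{-1/10}$.
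\end{proof}

\begin{Rema}\upshape
The theorem does not extend to all polynomials on the polydisc, for which we let $\Inf_jF=\|F-F|_{z_j=0}\|_2^2$. Put $\psi(z)=\frac{1+z}{1-z}$ and $F=\psi^{-1}\big(\frac1N\sum_j\psi(z_j)\big)$. Then $F$ is an inner function with $F(0)=0$, so its variance is one. As $\psi^{-1}$ is $2$-Lipschitz on the right half-plane,
\[
\big|F-F|_{z_j=0}\big|\leq2\min\{1,|\psi(z_j)-1|/N\},
\]
and so all influences tend to zero as $N\to\infty$. The Fej\'er means of $F$ give polynomial examples.
\end{Rema}

The second application concerns the entropy of the Fourier spectrum.

\begin{Coro}\label{Coro:entropy}
For every $f\in\mathcal W^N$ with $0<\|f\|_\infty\leq1$
\begin{equation}\label{FEI}
\sum_{S\subset[N]}|\widehat f(S)|^2\log\frac{\|f\|_2^2}{|\widehat f(S)|^2}
\leq5\sum_{j=1}^N(\Inf_jf)^{\frac{10}{11}}\leq5\sum_{j=1}^N\|\partial_jf\|_1 .
\end{equation}
\end{Coro}

\begin{proof}
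The random set which takes the value $S$ with probability $|\widehat f(S)|^2/\|f\|_2^2$ contains $j$ with probability $p_j=\Inf_jf/\|f\|_2^2$. Its entropy is at most the sum of the entropies of these $N$ events, hence at most $\sum_jp_j\log(e/p_j)$. Since $\|f\|_2\leq1$, the left-hand side of \eqref{FEI} is at most $\sum_j\Inf_jf\,\log(e/\Inf_jf)$. The first inequality now follows from $x^{1/11}\log(e/x)\leq11e^{-10/11}<5$. The second one is \eqref{use} for $h=\partial_jf$.
\end{proof}

If $f$ is $\{\pm1\}$-valued on the cube, then the mean of $|\partial_jf|$ over the cube equals $\Inf_jf$. Thus the inequality between the outer terms of \eqref{FEI}, with some absolute constant and with all norms taken on $\{\pm1\}^N$ instead of $\T^N$, would imply the entropy--influence conjecture \cite{FK}. For progress on that conjecture see \cite{KKLMS}.

\section{Case 2: All multilinear forms}\label{sec:forms}

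We now turn to the forms in the original inequality of Bohnenblust and Hille. For $T\in\mathcal L_m^n$ and $i=(i_1,\dots,i_m)\in[n]^m$ we abbreviate $T_i=T(e_{i_1},\dots,e_{i_m})$.

\begin{Theo}\label{Theo:forms}
For all $m,n\in\N$ and every $T\in\mathcal L_m^n$
\begin{equation}\label{BHone}
\Big(\sum_{i\in[n]^m}|T_i|^{\frac{20m}{10m+1}}\Big)^{\frac{10m+1}{20m}}\leq\|T\|_\infty .
\end{equation}
Moreover, for each $1\leq k\leq m$
\begin{equation}\label{mixed}
\bigg(\sum_{j=1}^n\Big(\sum_{i\,:\,i_k=j}|T_i|^2\Big)^{\frac{10}{11}}\bigg)^{\frac{11}{20}}\leq\|T\|_\infty .
\end{equation}
\end{Theo}

A monomial shows that the constant one is optimal in both inequalities. The exponent in \eqref{BHone} is \eqref{scale} with $\vartheta=\frac1{10}$. Its distance from $2$ is of the largest possible order in $m$, since for $\vartheta>1$ there is no inequality with a constant independent of $n$.

The theorem contains information on the Sidon constant of $\mathcal L_m^n$ which is uniform in $m$.

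\begin{Coro}\label{Coro:Sidon}
For all $m,n\in\N$ and every $T\in\mathcal L_m^n$
\[
\sum_{i\in[n]^m}|T_i|\leq n^{\frac m2-\frac1{20}}\,\|T\|_\infty .
\]
In particular, if all coefficients of $T$ have modulus one, then $\|T\|_\infty\geq n^{1/20}\|T\|_2$.
\end{Coro}

This is H\"older's inequality applied to \eqref{BHone}. For fixed $n$ and large $m$, the estimate obtained in the same way from \eqref{BPS} is weaker than the trivial one given by Parseval's identity. By the corollary, for $n\geq2$ the ultraflat polynomials of Kahane \cite{Kah} have no multilinear counterpart, however large the degree.

To pass from influences to single coefficients we use a variant of the mixed norm inequality of Blei \cite{Blei}, which we state so that it also covers the next section.

\begin{Lemm}\label{Lemm:Blei}
Let $d\in\N$ and $f\in\mathcal W^N_{\leq d}$. Put $x_j=(\Inf_jf)^{10/11}$, $q=\frac{20d}{10d+1}$ and $\mathcal S=\{S\colon\widehat f(S)\neq0\}$. Then
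\[
\Big(\sum_{S}|\widehat f(S)|^q\Big)^{\frac2q}\leq
\Big(\frac1d\sum_{j=1}^Nx_j+\sum_{|S|<d}|\widehat f(S)|^2\Big)\Big(\sum_{S\in\mathcal S}x^S\Big)^{\frac1{10d}} .
\]
\end{Lemm}

\begin{proof}
We may discard the variables on which $f$ does not depend, so that all $x_j$ are positive. Let $\varepsilon=\frac1{10d}$, so that $q=\frac2{1+\varepsilon}$ and
\[
|\widehat f(S)|^q=\big(|\widehat f(S)|^2(x^S)^{-\varepsilon}\big)^{\frac1{1+\varepsilon}}\,(x^S)^{\frac\varepsilon{1+\varepsilon}} .
\]
By H\"older's inequality
\[
\Big(\sum_{S}|\widehat f(S)|^q\Big)^{\frac2q}\leq
\Big(\sum_{S\in\mathcal S}|\widehat f(S)|^2(x^S)^{-\varepsilon}\Big)\Big(\sum_{S\in\mathcal S}x^S\Big)^{\varepsilon}.
\]
For $|S|\leq d$ the inequality between the geometric and the arithmetic mean gives
\[
(x^S)^{-\varepsilon}=\prod_{j\in S}\big(x_j^{-1/10}\big)^{\frac1d}\leq\frac1d\sum_{j\in S}x_j^{-1/10}+\frac{d-|S|}d .
\]
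It remains to multiply by $|\widehat f(S)|^2$, to sum over $S$, and to observe that $x_j^{-1/10}\Inf_jf=x_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theo:forms}]
Assume that $\|T\|_\infty=1$. We regard $T$ as an $m$-homogeneous element of $\mathcal W^{mn}$ whose variables are divided into blocks $K_1,\dots,K_m$, each monomial containing exactly one variable from each block. If $j\in K_k$, then $\partial_jT$ does not depend on the variables in $K_k$. So Lemma \ref{Lemm:Cauchy} shows that $\sum_{j\in K_k}|\partial_jT|\leq1$ on $\T^{mn}$. With $x_j=(\Inf_jT)^{10/11}$, inequality \eqref{use} yields
\[
\sum_{j\in K_k}x_j\leq\sum_{j\in K_k}\|\partial_jT\|_1\leq1,
\]
which is \eqref{mixed}. It follows that
\[
\frac1m\sum_{j=1}^{mn}x_j\leq1\quad\text{ and }\quad
\sum_{S\in\mathcal S}x^S\leq\prod_{k=1}^m\sum_{j\in K_k}x_j\leq1 .
\]
Since $T$ has no terms of degree less than $m$, Lemma \ref{Lemm:Blei} gives \eqref{BHone}.
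\end{proof}

If Theorem \ref{Theo:main} holds with an exponent $\theta$ in place of $\frac{11}{20}$, then the same proof gives the exponent \eqref{scale} with $\vartheta=2\theta-1$. By \eqref{thetamax} this route alone cannot lead beyond $\vartheta=0.54$, so a positive answer to the following question needs a further idea.

\begin{Ques}
Does the Bohnenblust--Hille inequality for complex $m$-linear forms hold with the exponent $2m/(m+\vartheta)$ and a constant independent of $m$ for every $\vartheta<1$, or even for $\vartheta=1$?
\end{Ques}

\section{Case 3: All degree-$d$ multi-affine polynomials}\label{sec:degree}

Neither the block structure nor homogeneity is needed if we allow an absolute constant.

\begin{Theo}\label{Theo:degree}
For all $d,N\in\N$ and every $f\in\mathcal W^N_{\leq d}$ with $\|f\|_\infty\leq1$ we have
\begin{equation}\label{BHdegree}
\Big(\sum_{|S|\leq d}|\widehat f(S)|^{\frac{20d}{10d+1}}\Big)^{\frac{10d+1}{20d}}\leq\sqrt5
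\end{equation}
and
\begin{equation}\label{sumInf}
\sum_{j=1}^N(\Inf_jf)^{\frac{10}{11}}\leq e\,d .
\end{equation}
\end{Theo}

These two inequalities give two kinds of approximation.

\begin{Coro}\label{Coro:approx}
Let $f\in\mathcal W^N_{\leq d}$ with $\|f\|_\infty\leq1$, and let $0<\varepsilon<1$.
\begin{enumerate}
\item[(i)] There is $g\in\mathcal W^N_{\leq d}$ with at most $(5/\varepsilon)^{10d}$ monomials such that $\|f-g\|_2^2\leq\varepsilon$.
\item[(ii)] There is $g\in\mathcal W^N_{\leq d}$ depending on at most $(ed)^{11}\varepsilon^{-10}$ variables such that $\|g\|_\infty\leq1$ and $\|f-g\|_2^2\leq\varepsilon$.
\end{enumerate}
\end{Coro}

For fixed $\varepsilon$, a Bohnenblust--Hille inequality with a constant of polynomial growth gives $d^{O(d)}$ monomials in (i). The order $2^{O(d)}$ is best possible. Indeed, the Rudin--Shapiro recursion
\[
F_0=G_0=1,\qquad F_k=F_{k-1}+z_kG_{k-1},\qquad G_k=F_{k-1}-z_kG_{k-1}
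\]
produces a polynomial $F_d\in\mathcal W^d$ with $2^d$ coefficients $\pm1$ and $\|F_d\|_\infty\leq\sqrt2\,\|F_d\|_2$.

Statement (ii) marks an exponential gap between the torus and the cube. By the theorem of Dinur, Friedgut, Kindler and O'Donnell \cite{DFKO}, a function $\{\pm1\}^N\to[-1,1]$ of degree $d$ is close to a function of $2^{O(d)}$ variables. This many are needed for the address function $f(x,y)=y_x$, where $x\in\{\pm1\}^{d-1}$ selects one of $2^{d-1}$ further variables.

\begin{proof}[Proof of Theorem \ref{Theo:degree}]
We first recall the classical estimate
\begin{equation}\label{gradient}
\sum_{j=1}^N|\partial_jf(z)|\leq e\,d,\qquad z\in\T^N .
\end{equation}
If $w$ lies in the closed unit polydisc, then the maximum principle for the polynomial $\lambda\mapsto\lambda^df(w/\lambda)$ shows that $|f(Rw)|\leq R^d$ for $R\geq1$. Choose $\xi\in\T^N$ with $\xi_j\partial_jf(z)=|\partial_jf(z)|$ for all $j$. Then $|f(z+\lambda\xi)|\leq(1+\frac1d)^d\leq e$ for $|\lambda|=\frac1d$, and Cauchy's estimate for the derivative at $\lambda=0$ is \eqref{gradient}.

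By Lemma \ref{Lemm:Cauchy} we can apply \eqref{use} to each $\partial_jf$, and integrating \eqref{gradient} we obtain \eqref{sumInf}. In the notation of Lemma \ref{Lemm:Blei} this means that $\sum_jx_j\leq ed$, and hence
\[
\sum_{S\in\mathcal S}x^S\leq\prod_{j=1}^N(1+x_j)\leq e^{ed}.
\]
Since $\|f\|_2\leq1$, that lemma bounds the square of the left-hand side of \eqref{BHdegree} by $(e+1)\,e^{e/10}<5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro:approx}]
(i) Let $c_1\geq c_2\geq\dots$ be the moduli of the coefficients of $f$, and let $q=\frac{20d}{10d+1}$. Put $M=\lfloor(5/\varepsilon)^{10d}\rfloor$. For $k>M$ we have $c_k^q\leq\|c\|_q^q/(M+1)$. As $\frac{2-q}q=\frac1{10d}$, it follows from \eqref{BHdegree} that
\[
\sum_{k>M}c_k^2\leq\Big(\frac{\|c\|_q^q}{M+1}\Big)^{\frac{2-q}q}\|c\|_q^q\leq\frac5{(M+1)^{\frac1{10d}}}\leq\varepsilon .
\]
So it suffices to keep the $M$ largest terms of $f$.

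(ii) Let $t=(\varepsilon/(ed))^{11}$ and $K=\{j\colon\Inf_jf>t\}$. By \eqref{sumInf} we have $|K|\leq ed\,t^{-10/11}=(ed)^{11}\varepsilon^{-10}$. Let $g$ be obtained from $f$ by putting $z_j=0$ for all $j\notin K$. Then $\|g\|_\infty\leq1$ and, again by \eqref{sumInf},
\[
\|f-g\|_2^2\leq\sum_{j\notin K}\Inf_jf\leq t^{\frac1{11}}\,ed=\varepsilon .\qedhere
\]
\end{proof}

The address function shows that \eqref{sumInf} fails by an exponential factor if $f$ is only assumed to be bounded on the cube. It is no obstruction to \eqref{BHdegree}, and this leads to the following problem.

\begin{Ques}\label{Ques:cube}
Are there absolute constants $\vartheta,C>0$ such that every function $f\colon\{\pm1\}^N\to[-1,1]$ of degree at most $d$ satisfies
\[
\Big(\sum_{|S|\leq d}|\widehat f(S)|^{\frac{2d}{d+\vartheta}}\Big)^{\frac{d+\vartheta}{2d}}\leq C\,?
\]
\end{Ques}

\end{document}
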